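\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{cor}[Thm]{Corollary}
\newtheorem{lem}[Thm]{Lemma}
\newtheorem{prop}[Thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\pd}{\partial}
\newcommand{\av}[1]{[\![\,#1\,]\!]}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ran}{Ran}
\def\epsilon{\varepsilon}
\def\phi{\varphi}

\begin{document}

\title[Scale-critical convection terms and potentials]{Determination of scale-critical convection terms and potentials from one boundary patch}
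\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $\pd_tu-\Delta u+A\cdot\nabla u+(\nabla\cdot B)u+qu=0$ on a Lipschitz domain of $\R^n$, $n\ge2$. The coefficients are real, depend on space and time, and satisfy only $A,B\in L^{n+2}$ and $q\in L^{(n+2)/2}$. We prove that two such equations have the same Dirichlet-to-Neumann map on an arbitrary open piece of the boundary if and only if they are gauge equivalent. No time regularity and no knowledge of the coefficients at the boundary are assumed. Below these exponents the direct problem loses uniqueness. The result removes all the additional hypotheses from the main theorem of Caro and Kian, and extends it to critical coefficients and local data. The proof replaces geometric optics solutions by a two-term expansion of a Fredholm determinant fixed by the measurements.
\end{abstract}

\maketitle

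\section{Introduction}

\subsection{Statement of the problem}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded connected Lipschitz domain, let $\Gamma\subset\pd\Omega$ be open and nonempty, and let $Q=\Omega\times(0,T)$. Throughout the paper $p=n+2$, and $\mathcal C(\Omega)$ is the space of real triples
$$c=(A,B,q)\in L^p(Q)^n\times L^p(Q)^n\times L^{p/2}(Q).$$
For $c\in\mathcal C(\Omega)$ we consider the problem
\begin{equation}\label{ibvp}
\begin{cases}
L_cu:=\pd_tu-\Delta u+A\cdot\nabla u+(\nabla\cdot B)u+qu=0&\text{in }Q,\\
u(\cdot,0)=0&\text{in }\Omega,\\
u=g&\text{on }\pd\Omega\times(0,T).
\end{cases}
\end{equation}
Let $\mathcal H_\Gamma$ be the space of smooth functions on $\overline Q$ with compact support in $(\Omega\cup\Gamma)\times(0,T)$. The local Dirichlet-to-Neumann (DN) map is the bilinear form
$$\Lambda^\Gamma_c(g,w)=\int_Q\big[-u\pd_tw+\nabla u\cdot\nabla w+(A\cdot\nabla u)w-B\cdot\nabla(uw)+quw\big]dxdt,\qquad g,w\in\mathcal H_\Gamma.$$
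Thus both the input and the observed flux $\pd_\nu u-(B\cdot\nu)u$ are confined to $\Gamma$. Our aim is to describe exactly what $\Lambda_c^\Gamma$ says about $c$.

\subsection{Motivations}
In transport models $A$ is a velocity field and the zero order term is a reaction rate. Such fields can be unbounded and irregular in time, and often only part of the boundary is accessible. The norm of $\mathcal C(\Omega)$ is invariant under parabolic scaling. On the isotropic Lebesgue scale, $\mathcal C(\Omega)$ is the limiting class of the energy theory of \cite{LSU}.

\subsection{Obstruction to uniqueness}
The substitution $u\mapsto e^\phi u$ turns $L_{c_1}$ into $L_{c_2}$ when
\begin{equation}\label{gauge}
A_2=A_1+2\nabla\phi,\qquad \pd_t\phi=\nabla\cdot F+F_0,
\end{equation}
where
$$F=B_1+\nabla\phi-B_2,\qquad F_0=q_1-q_2-|\nabla\phi|^2-A_1\cdot\nabla\phi.$$
It preserves the measurements if $\phi=F\cdot\nu=0$ on $\Gamma\times(0,T)$. Accordingly, we call $c_1$ and $c_2$ \emph{gauge equivalent relative to $\Gamma$} if there is $\phi\in L^p(0,T;W^{1,p}(\Omega))$, vanishing on $\Gamma\times(0,T)$, such that
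\begin{equation}\label{gaugew}
A_2=A_1+2\nabla\phi,\qquad\int_Q(\phi\,\pd_tw-F\cdot\nabla w+F_0w)\,dxdt=0\quad\text{for all }w\in\mathcal H_\Gamma.
\end{equation}

\subsection{State of the art}
Time-dependent potentials were recovered by Isakov \cite{Is} and, from lateral data alone, by Choulli and Kian \cite{ChK}. The closest work to ours is that of Caro and Kian \cite{CK}. They take $\Gamma=\pd\Omega$, $\R^n\setminus\Omega$ connected, $A_j,B_j$ bounded, and $q_j\in C_tL_x^{2n/3}$ or $q_j\in L^\infty_tL^\ell_x$ with $\ell>2n/3$. Their Theorem 1.1 gives $dA_1=dA_2$. It gives \eqref{gauge} under three further assumptions:
\begin{itemize}
\item $A_1-A_2$ is Lipschitz in time with values in $L^n$ (in $L^{2+\epsilon}$ if $n=2$);
\item $\nabla\cdot(A_1-A_2)$, $\nabla\cdot(B_1-B_2)$ and $q_1-q_2$ are bounded;
\item the normal traces of $A_1-A_2$ and $B_1-B_2$ satisfy a linear relation.
\end{itemize}

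Later papers reduce the data for more regular coefficients. Partial flux measurements are treated in \cite{SV,Pu}, and on certain manifolds in \cite{MPV,LP}. Buisson \cite{Bu} uses inputs on the whole boundary and the flux near the part illuminated from an exterior point. He assumes $A_j\in C_tC^2_x\cap C^1_tC_x$, $q_j\in L^\infty$, and $A_1=A_2$ on the lateral boundary. Local data are treated in \cite{KP} when the inaccessible boundary is flat, and in \cite[Corollary 1.3]{CK} when the coefficients are known near $\pd\Omega$.

For elliptic equations in dimension $n\ge3$, recent preprints obtain smooth coefficients from one patch \cite{OA,Ca} and $W^{1,2}$ conductivities from full data \cite{CJLT}. We do not use those results.

\subsection{Main result}

\begin{Thm}\label{main}
Let $c_1,c_2\in\mathcal C(\Omega)$. Then $\Lambda^\Gamma_{c_1}=\Lambda^\Gamma_{c_2}$ if and only if $c_1$ and $c_2$ are gauge equivalent relative to $\Gamma$.
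\end{Thm}

The gauge disappears in the following cases. The second is the Fokker--Planck equation $\pd_tu-\Delta u+\nabla\cdot(Au)=0$.

\begin{cor}\label{cor}
Let $c_1,c_2\in\mathcal C(\Omega)$ and $\Lambda^\Gamma_{c_1}=\Lambda^\Gamma_{c_2}$.
\begin{enumerate}
\item If $B_1=B_2$ and $q_1=q_2$, then $A_1=A_2$.
\item If $c_j=(A_j,A_j,0)$ for $j=1,2$, then $A_1=A_2$.
\item If $A_1=A_2$, then $\nabla\cdot B_1+q_1=\nabla\cdot B_2+q_2$.
\end{enumerate}
\end{cor}

\subsection{Comments about our results}
Theorem \ref{main} covers all real coefficients considered in \cite{CK}. Indeed, Bogovski\u{\i}'s operator writes any $q\in L^\infty_tL_x^{2n/3}$ as its spatial mean plus $\nabla\cdot B'$, where $B'\in L^\infty_tW_0^{1,2n/3}\subset L^\infty_tL^{2n}_x\subset L^p$. Moving $B'$ into $B$ does not change the DN map. The three further assumptions above are therefore unnecessary. The time regularity of $\phi$ is part of our conclusion.

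The exponent $p$ cannot be lowered. Suppose $0\in\Omega$, and let $f$ be the indicator of $\{|x|^2<t<\delta\}$ with $\delta$ small. Let $u$ solve $\pd_tu-\Delta u=f$ with zero initial and boundary values. Then $u\ge t/C$ where $f=1$, so $q=-f/u$ lies in $L^{\ell/2}(Q)$ for every $\ell<p$. For this potential $u$ solves \eqref{ibvp} with $g=0$, and its flux on $\Gamma$ is nonzero by unique continuation. So the DN map is not defined.

Nor can inputs and observations be placed on arbitrary disjoint sets. On $\Omega'\times(0,1)$, separation of variables shows that the potentials $q(x_n)$ and $q(1-x_n)$ give the same map from bottom inputs to top fluxes; compare \cite{DKN}. We do not treat complex coefficients or the general mixed-norm classes of \cite{LSU}.

The proof works on time windows of length about $h$. The Appell transform turns $L_c$ into a perturbed harmonic oscillator, as in the Carleman estimates of \cite{Es,KT}. The data fix a Fredholm determinant of its propagator, up to an exponentially small error. The part of the logarithm that is linear in $c$ sees $dA$ at order $h^{-n}$ and the potential at order $h^{1-n}$. The nonlinear part is also of order $h^{1-n}$, and the main point is its continuity with respect to $(A,B)\in L^4$. This lets us approximate a gauge whose time regularity is not yet known. For this step we need a Carleman estimate only on a subspace of controlled codimension.

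Averaging over parameters goes back to \cite{HT}. Schatten norms are used in place of estimates for individual solutions in \cite{CJLT}.

\subsection{Outline}
Section 2 treats the direct problem, the gauge and unique continuation. Section 3 introduces the determinant, and Section 4 expands it. Section 5 proves Theorem \ref{main} and Corollary \ref{cor}.

\section{Preliminary results}

For an open set $\cV$ and an interval $I$, put
$$X=C(\overline I;L^2(\cV))\cap L^2(I;H^1(\cV)),\qquad Y=L^2(I;H^{-1}(\cV))+L^{\frac{2p}{p+2}}(\cV\times I).$$
Let $X_0$ be the subspace of $X$ obtained with $H_0^1$ in place of $H^1$. The H\"older and Gagliardo--Nirenberg inequalities give
\begin{equation}\label{GN}
\|bu\|_{L^2}\le C\|b\|_{L^p}\|u\|_{L^\infty L^2}^{2/p}\|\nabla u\|_{L^2}^{n/p},\qquad u\in X_0.
\end{equation}
Hence the lower order part of $L_c$ maps $X_0$ (and $X$, if $\cV=\Omega$) into $Y$, with small norm on short intervals. It follows that $L_cu=f\in Y$, with initial value in $L^2$, has a unique solution in $X_0$. This solution satisfies the energy identity and depends continuously on the data and on $c$; see \cite[Chapter III]{LSU}. In particular \eqref{ibvp} is well posed, and $\Lambda_c^\Gamma(g,w)$ is continuous in $c$.

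For each $x\in\Gamma$ choose a ball centred at $x$, of radius at most $1$, that meets $\pd\Omega$ only in $\Gamma$. Let $\cO$ be the union of $\Omega$ and these balls, and let $\omega=\cO\setminus\overline\Omega$. We extend the coefficients by zero. For $c\in\mathcal C(\cO)$ let $\cU_c(t,t')$, $t'\le t$, be the Dirichlet propagator of $L_c$ on $L^2(\cO)$. It is strongly continuous. We say that $c_1$ and $c_2$ are \emph{matched on $\cV$} if
$$1_\cV\,\cU_{c_1}(t,t')1_\cV=1_\cV\,\cU_{c_2}(t,t')1_\cV\quad\text{for all }0<t'<t<T.$$

\begin{lem}\label{match}
If $\Lambda^\Gamma_{c_1}=\Lambda^\Gamma_{c_2}$, then $c_1$ and $c_2$ are matched on $\omega$.
\end{lem}

\begin{proof}
Let $u_j^g$ solve \eqref{ibvp} with $c=c_j$, and extend $z^g=u_2^g-u_1^g\in X_0$ by zero. The hypothesis says that $L_{c_2}z^g=(L_{c_1}-L_{c_2})u_1^g$ in $\cO\times(0,T)$.

Let $f\in C_c^\infty(\omega\times(0,T))$, and let $u\in X_0$ solve $L_{c_1}u=f$ in $\cO$ with $u(0)=0$. Fix $T'<T$. Cut $u$ off near $T$, mollify in time and approximate in $H^1_0(\cO)$. This gives $g_k\in C_c^\infty(\cO\times(0,T))$ with $g_k\to u$ in $X_0$ and $\pd_tg_k\to\pd_tu$ in $Y$ on $(0,T')$.

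On $\Omega\times(0,T')$ we then have $L_{c_1}g_k\to0$ in $Y$. Hence $u_1^{g_k}\to u$ in $X$, and $z^{g_k}$ has a limit $z\in X_0$. Thus $L_{c_2}(u+z)=f$ in $\cO\times(0,T')$, and $z=0$ in $\omega$. Duhamel's formula and strong continuity finish the proof.
\end{proof}

Suppose $\phi\in L^p_tW^{1,p}_x$ and $\pd_t\phi=\nabla\cdot F+F_0$ for some $F\in L^p$ and $F_0\in L^{p/2}$. We set
$$c^\phi=\big(A+2\nabla\phi,\ B+\nabla\phi-F,\ q-F_0-|\nabla\phi|^2-A\cdot\nabla\phi\big).$$
The operator $L_{c^\phi}$ does not depend on the choice of $(F,F_0)$, and successive transformations correspond to adding the functions $\phi$. The class of such $\phi$ is stable under multiplication by smooth functions of $x$.

\begin{lem}\label{gaugelem}
Gauge equivalent triples have the same DN map. If $\phi$ is as above and is supported in a compact subset of $\cO$ with respect to $x$, then
$$\cU_{c^\phi}(t,t')=e^{\phi(t)}\cU_c(t,t')e^{-\phi(t')}$$
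for all $t'<t$ outside a null set of times.
\end{lem}

\begin{proof}
Assume first that $\phi,F,F_0$ are smooth in time. Since $p>n$, multiplication by $e^{\pm\phi}$ preserves $H^1$ and $H_0^1$. Subtract the integrand defining $\Lambda_c^\Gamma$, evaluated at $(u,e^\phi w)$, from the one for $c^\phi$, evaluated at $(e^\phi u,w)$. The result is
$$\pd_t\phi\,v+F\cdot\nabla v-F_0v,\qquad v=e^\phi uw.$$
Its integral is zero. This proves the formula for the propagators. In the situation of \eqref{gaugew}, $(e^\phi-1)g$ and $(e^\phi-1)w$ vanish on $\pd\Omega$, so it also proves the equality of the DN maps.

In general, extend $\phi$ evenly and $F,F_0$ oddly across $t=0$ and $t=T$, and mollify in time. The relation between $\phi,F,F_0$ is preserved, and $c^{\phi_k}\to c^\phi$ in $\mathcal C$. Along a subsequence, $\phi_k(t)\to\phi(t)$ uniformly for almost every $t$. We conclude by continuity with respect to the coefficients.
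\end{proof}

\begin{lem}\label{ucp}
Let $\cV\subset\cO$ be open and connected, and let $c\in\mathcal C(\cO)$. Suppose that $u$ is locally in $X$ and solves $L_cu=0$, or the adjoint equation, in $\cV\times I$. If $u=0$ in $\cV'\times I$ for some nonempty open $\cV'\subset\cV$, then $u=0$.
\end{lem}

\begin{proof}
We use the following result of Koch and Tataru \cite[Theorem 2 and the property (UCP) stated after it]{KT}. Let $u$ solve
$$\pd_tu+\Delta u=V_0u+W_1\cdot\nabla u+\nabla\cdot(W_2u),\qquad t>t_0.$$
Assume that $V_0$ is small in $L^1_tL^\infty_x+L^\infty_tL^{n/2}_x$ (in $L^2$ if $n=2$), and that
$$\sum_{i\ge0}\|W_j\|_{L^p(\{e^{-4i-4}<t-t_0<e^{-4i}\})}<\infty,\qquad j=1,2.$$
If $u(\cdot,t_0)$ vanishes on an open set, then it vanishes near the closure of that set.

After reversing time if necessary, our equation has this form. The condition on $V_0$ holds on short intervals, since $L^{p/2}$ embeds in the stated space. The series converges geometrically whenever the maximal function of $t\mapsto\|W_j(t)\|_{L^p}^p$ is finite at $t_0$. This is true for almost every $t_0$, and then $u(\cdot,t_0)=0$ by connectedness.
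\end{proof}

\section{A determinant fixed by the measurements}

We write $\BB_\rho=\{|x|<\rho\}$. For operators, $\|\cdot\|_\ell$ is the Schatten norm; see \cite{Si} for its standard properties. Fix $r\ge4$ and put $E_*=r^2/4$. Choose $S\ge2$, and define $\gamma$ and $R$, so that
$$\gamma=Sr^2+2S+2,\qquad\cosh^2S\ge32\gamma,\qquad R=R(r)=\gamma+6.$$
In particular $\cosh S\ge8r$ and $R>r+1$. In Sections 3 and 4 we assume $\overline{\BB_R}\subset\cO$. Except in $\cU_c$, the coefficients are restricted to $\BB_R$ and extended by zero. The parameter $h>0$ is small depending on the triples involved. The constants $C$ depend only on $n$ and $r$.

\subsection{Reduction to the harmonic oscillator}
Fix $x_0,\xi\in\BB_{1/4}$. For $t_0\in(h,T-h)$ introduce $(y,s)\in\R^n\times[-S,S]$ by
\begin{equation}\label{coord}
x=x_0+y\sech s+\xi\tanh s,\qquad t=t_0+h\tanh s,
\end{equation}
and write
$$u=(\cosh s)^{n/2}e^\Theta w,\qquad\Theta=\frac{(|y|^2-|\xi|^2)\tanh s-2\xi\cdot y\sech s}{4h}.$$
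In these variables
$$h\sech^2s\,(\pd_t-\Delta_x)=\pd_s+2h\nabla_y\Theta\cdot\nabla_y-h\Delta_y,\qquad\pd_s\Theta+h|\nabla_y\Theta|^2=\frac{|y|^2}{4h}.$$
So $L_cu=0$ becomes $(\pd_s+\cN+V(s))w=0$, where $\cN=-h\Delta_y+|y|^2/4h$ and
\begin{equation}\label{V}
\begin{split}
\langle V(s)w,v\rangle=\sech^2s\int\Big[&A\cdot\big(\cosh s\;h\nabla w+\tfrac12(y\sinh s-\xi)w\big)\bar v\\
&-\cosh s\;B\cdot h\nabla(w\bar v)+hqw\bar v\Big]dy.
\end{split}
\end{equation}
The eigenvalues $\lambda_j\in\frac n2+\mathbb N_0$ of $\cN$ do not depend on $h$. Let $e_j$ be a real orthonormal eigenbasis. Write $V=V'+V''$, where $V''$ is the term containing $q$. Extend $V$ to $s\in\R$ by $V(2S-s)=V(s)^*$ and $4S$-periodicity, and extend scalar functions of $(y,s)$ in the same way.

Put $a=|A|+|B|$, $b=a+|q|^{1/2}$ and $\cD w=(w,h\nabla w)$. On an $s$-interval of length at most $4S$ we use the norms
$$\|w\|_+^2=\sup_s\|w(s)\|^2+\int\langle(\cN+h^{-1})w,w\rangle ds,\qquad\|f\|_-=\sup_{\|w\|_+\le1}\int|\langle f,w\rangle|ds.$$
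Unmarked norms of functions are $L^2$ norms. Clearly $\|\cD w\|\le h^{1/2}\|w\|_+$. By \eqref{GN} and the absolute continuity of $\int b^p\,dxdt$,
$$\|bw\|\le\epsilon h^{-1/2}\|w\|_+,$$
where $\epsilon=\epsilon(h,c)$ is independent of $t_0$ and tends to $0$ with $h$. Each term of $V'$ contains at most one derivative. Therefore
\begin{equation}\label{Vb}
\|Vw\|_-\le C\epsilon\|w\|_+,\qquad\|V'w\|_-\le Ch^{1/2}\|a\cD w\|,\qquad\|V''w\|_-\le\epsilon h^{1/2}\||q|^{1/2}w\|,
\end{equation}
and the same bounds hold for the adjoints.

\begin{lem}\label{energy}
Let $P$ be the identity or one of the projections $P_\lambda=1(\cN\le\lambda)$. Let $H(s)$ be a real function of $\cN$ with $\frac12\cN+h^{-1}\le H(s)\le\cN+Ch^{-1}$. Then solutions of $\pd_sw+Hw+PVw=Pf$ with values in $\Ran P$ satisfy
\begin{equation}\label{en}
\|w\|_+\le C(\|w(s_0)\|+\|f\|_-),
\end{equation}
where $s_0$ is the initial time. If $w(s+4S)=-w(s)$, the term $\|w(s_0)\|$ can be omitted over a period. The propagator over $[-S,S]$ has trace norm at most $C$. For $P=P_\lambda$ it converges in norm, as $\lambda\to\infty$, to the one for $P=1$.
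\end{lem}

\begin{proof}
The energy identity and \eqref{Vb} give \eqref{en}. In the antiperiodic case, start from a time at which $\|w(s_0)\|^2\le h\|w\|_+^2$.

On an interval of fixed length, write the propagator as
$$U(s_1,s_0)=\frac1{s_1-s_0}\int_{s_0}^{s_1}U(s_1,s)\big(P_\tau+(1-P_\tau)\big)U(s,s_0)\,ds.$$
The first part has trace norm at most $C\tau^n$. The second has norm at most $C/\tau$, by \eqref{en} for $U$ and $U^*$. So the $k$th singular value is at most $Ck^{-1/(n+1)}$. Cutting $[-S,S]$ into $n+2$ pieces gives the trace norm bound.

Applying \eqref{en} with source $PV(P-1)w$ shows that the truncated propagators and their adjoints converge strongly. The same splitting turns this into norm convergence, since $P_\tau$ has finite rank.
\end{proof}

\subsection{The determinant}
Let $U_c$ be the propagator of $\pd_s+\cN+V$ from $-S$ to $S$. Lemma \ref{energy} gives $\|U_c\|_1\le Ce^{2S/h}$. For $0<E<E_*$ we set
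$$\mu=E/h,\qquad\cF_c=\log\det(1+e^{4S\mu}U_c^*U_c).$$

\begin{prop}\label{data}
If $c_1$ and $c_2$ are matched on $\BB_1$, then $|\cF_{c_1}-\cF_{c_2}|\le Ce^{-1/h}$.
\end{prop}

\begin{proof}
Let $t_\pm=t_0\pm h\tanh S$. Let $\tilde\cU_c$ be the propagator on $\R^n$ from $t_-$ to $t_+$ for the restricted coefficients. Then $\|\tilde\cU_c\|\le C$.

A solution $\tilde u$ with compactly supported initial value solves the heat equation for $|x|>R$. So $\tilde u$ and $\nabla\tilde u$ are $O(e^{-(|x|-R')^2/4(t-t_-)})$ at infinity, for some $R'$. Since $t-t_-\le h(1+\tanh s)$, the corresponding $w$ has Gaussian decay, and $\|w\|_+<\infty$. Up to unitary changes of variable, therefore,
$$U_c=e^{-\Theta(S)}\,\tilde\cU_c\,e^{\Theta(-S)}.$$
We have $\pm\Theta(\pm S)\ge(|y|^2/2-1)/4h$. Both multipliers are thus at most $e^{1/4h}$. They are at most $e^{(1/4-\gamma)/h}$ for $x\notin\BB_1$, because there $|y|\ge\frac12\cosh S$.

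Now let $\tilde u(t_-)=f\in L^2(\BB_1)$. The energy estimate for $e^\vartheta\tilde u$, with
$$\vartheta=h^{-1}\min(|x|,R)-2h^{-2}(t-t_-),$$
gives $\|e^\vartheta\tilde u\|_X\le Ce^{1/h}\|f\|$. Here we use $2|A\cdot\nabla\vartheta|\le|A|^2+h^{-2}$ and \eqref{GN}. Hence the $X$ norm of $\tilde u$ on $\{|x|>R-1\}$ is at most $Ch^{-1}e^{(6-R)/h}\|f\|$. Cut $\tilde u$ off between $\BB_{R-1}$ and $\BB_R$, and compare it with the Dirichlet solution in $\cO$. This gives
$$\|1_{\BB_1}(\tilde\cU_c-\cU_c(t_+,t_-))1_{\BB_1}\|\le Ch^{-1}e^{(6-R)/h}.$$
Altogether $\|U_{c_1}-U_{c_2}\|\le Ce^{(1-\gamma)/h}$. Finally,
$$|\cF_{c_1}-\cF_{c_2}|\le e^{4S\mu}\|U_{c_1}-U_{c_2}\|\,(\|U_{c_1}\|_1+\|U_{c_2}\|_1)\le Ce^{-1/h}.\qedhere$$
\end{proof}

\section{Carleman estimate and expansion of the determinant}

Put $\lambda_*=(2E_*+4)/h$, $\Pi=P_{\lambda_*}$ and $\mathsf n(\lambda)=(1+e^{4S\lambda})^{-1}$. We define the remainder
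$$\cE_c=\cF_c-\cF_0+2\int_{-S}^S\tr\big(\mathsf n(\cN-\mu)\Pi V(s)\Pi\big)ds.$$
We measure functions $f$ of $(t_0,E)$ by
$$\av f=h^{n-1}\int_h^{T-h}\int_0^{E_*}|f|\,dE\,dt_0.$$
Lebesgue norms of coefficients are taken over $\BB_R\times(0,T)$. This section proves the following result, in which nothing is asked of the potentials $q^k$ beyond $q^k\in L^{p/2}$.

\begin{prop}\label{key}
For every $c\in\mathcal C(\cO)$ we have $\limsup_{h\to0}\av{\cE_c}<\infty$. If $c^k\in\mathcal C(\cO)$ and $(A^k,B^k)\to(A,B)$ in $L^4$, then
$$\lim_{k\to\infty}\limsup_{h\to0}\av{\cE_{c^k}-\cE_c}=0.$$
\end{prop}

By Lemma \ref{energy} and Fatou's lemma, we may replace $L^2(\R^n)$ by $\Ran P_\lambda$ with $\lambda\ge\lambda_*$, provided all bounds are uniform in $\lambda$. We do so for the rest of the section. Then $V(s)$ is a square integrable matrix function, since $p/2\ge2$.

\subsection{An antiperiodic problem}
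On functions with $w(s+4S)=-w(s)$, consider
$$D_0=\pd_s+\cN-\mu,\qquad D=D_0+V,\qquad W=\lambda_*\Pi,$$
and
$$G=D_0^{-1}\Pi,\qquad\cR_0=(D_0+W)^{-1},\qquad\cR=(D+W)^{-1}.$$
The eigenvalues of $\pd_s$ are $i\sigma$ with $\sigma\in\frac\pi{2S}(\mathbb Z+\frac12)$, so $\|G\|\le C$. Also $\cN-\mu+W\ge\frac12\cN+2h^{-1}$. Lemma \ref{energy} therefore gives
\begin{equation}\label{res}
\|e^\psi\cR f\|_+\le C\|e^\psi f\|_-
\end{equation}
for every periodic $\psi(s)$ with $|\psi'|\le1/h$, and likewise for $\cR_0$.

Let $\mathbb H=L^2((-S,3S);\Ran\Pi)$. On this space define
$$K=W\cR VG,\qquad\text{so that}\quad1+K=(1-W\cR)(1+WG).$$
The operator $K$ is a product of two Hilbert--Schmidt operators. The next formula is of a classical type; compare \cite{GM}.

\begin{lem}\label{detlem}
We have $\log|\det(1+K)|=\cF_c-\cF_0+O(e^{-1/h})$.
\end{lem}

\begin{proof}
Replace $V$ by $zV$. Let $\Psi(s)$ be the fundamental matrix of $D$ with $\Psi(-S)=1$, and put $M_z=\Psi(3S)$. Let $M_z^W$ be the analogous matrix for $D+W$. For small $z$, the kernel of $D^{-1}$ is
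$$\Psi(s)\big[1_{s>s'}-(1+M_z)^{-1}M_z\big]\Psi(s')^{-1}.$$
Duhamel's formula thus gives
$$\pd_z\log\det(1+M_z)=\int\tr\big(V(s)D^{-1}(s-0,s)\big)ds,$$
and similarly for $M_z^W$ and $\cR$. On the other hand,
$$\pd_z\log\det(1+K)=\tr(VD^{-1}W\cR),$$
and $D^{-1}W\cR=D^{-1}-\cR$ has a continuous kernel. Integrating in $z$ and continuing analytically to $z=1$, we obtain
$$\det(1+K)=\frac{\det(1+M_1)}{\det(1+M_0)}\cdot\frac{\det(1+M^W_0)}{\det(1+M^W_1)}.$$
By the reflection of $V$, we have $M_1=e^{4S\mu}U_c^*U_c$. By Lemma \ref{energy}, $\|M_0^W\|_1+\|M_1^W\|_1\le Ce^{-4S/h}$.
\end{proof}

\subsection{Schatten estimates}
Let $\cT$ be diagonal in an orthonormal basis $(v_k)$ of $\mathbb H$, with eigenvalues $\tau_k$. For $\beta\ge0$ and $\ell\ge2$,
\begin{equation}\label{KSS}
\|\beta\cD\cT\|_\ell^\ell\le C_\ell\sum_k|\tau_k|^\ell\iint\beta^\ell|\cD v_k|^2\,dyds.
\end{equation}
This follows by complex interpolation of $\beta^z\cD|\cT|^z$. On $\re z=0$ its operator norm is at most $\|\cD\Pi\|\le C$. On $\re z=\ell/2$ its squared Hilbert--Schmidt norm is the sum in \eqref{KSS}.

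Mehler's formula for $e^{-h\cN}$ and Fubini's theorem give, respectively,
\begin{equation}\label{weyl}
\sum_{\lambda_j\le\lambda_*}|\cD e_j(y)|^2\le Ch^{-n},\qquad\int\!\!\iint\beta^\ell\,dyds\,dt_0\le C\|\beta\|_{L^\ell}^\ell,
\end{equation}
where $\beta$ is now a function of $(x,t)$ composed with \eqref{coord}.

Put $Z=W\cR_0G=G-\cR_0\Pi$. The operators $G$, $W\cR_0$ and $Z$ are diagonal in the basis $(4S)^{-1/2}e^{i\sigma s}e_j$. With $d_\sigma=i\sigma+\lambda_j-\mu$ and $\lambda_j\le\lambda_*$, we have
$$\sum_\sigma|d_\sigma|^{-\ell}\le\frac{C_\ell}{(1+|\lambda_j-\mu|)^{\ell-1}},\qquad\sum_\sigma\frac{\lambda_*^4}{|d_\sigma+\lambda_*|^4}\le\frac Ch,$$
and
$$\sum_\sigma\frac{\lambda_*}{|d_\sigma||d_\sigma+\lambda_*|}\le C\log\frac{2\lambda_*}{|\lambda_j-\mu|}.$$
Integrating with $dE=h\,d\mu$ and using \eqref{KSS}--\eqref{weyl}, we find
\begin{align}
\av{\|\beta\cD G\|_\ell^\ell}&\le C\|\beta\|_{L^\ell}^\ell\quad(\ell=3,4),&\av{\|\beta\cD G\|_2^2}&\le C|\log h|\,\|\beta\|_{L^2}^2,\label{S1}\\
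\av{\|\beta\cD\cR_0^*W\|_4^4}&\le Ch^{-2}\|\beta\|_{L^4}^4,&\av{\|\beta\cD|Z|^{1/2}\|_2^2}&\le Ch^{-1}\|\beta\|_{L^2}^2.\label{S2}
\end{align}
These apply to $a$ and $b$, because $p\ge4$.

Split $K=K'+K''$, where
$$K'=W\cR_0V'G,\qquad K''=W\cR_0(V''-V\cR V)G.$$
The operator $K'$ is linear in $(A,B)$. By \eqref{Vb} and \eqref{res},
$$\|K'f\|\le C\|a\cD Gf\|,\qquad\|K''f\|\le C\epsilon\|b\cD Gf\|,$$
and
$$|\langle K''f,g\rangle|\le Ch\|b\cD Gf\|\,\|b\cD\cR_0^*Wg\|.$$
The last bound implies $\|K''\|_2\le Ch\|b\cD G\|_4\|b\cD\cR_0^*W\|_4$. Hence
\begin{align}
\av{\|K'\|_3^3}&\le C\|a\|_{L^3}^3,&\av{\|K''\|_3^3}&\le C\epsilon^3\|b\|_{L^3}^3,\label{K3}\\
\av{\|K'\|_2^2}&\le C|\log h|\,\|a\|_{L^2}^2,&\av{\|K''\|_2^2}&\le Ch\|b\|_{L^4}^4.\label{K2}
\end{align}

\subsection{The linear and quadratic terms}
Write $f\simeq g$ if $\av{f-g}\to0$ as $h\to0$. Define
$$\Phi(K)=\log|\det(1+K)|-\re\tr(K-\tfrac12K^2).$$

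\begin{lem}\label{quad}
We have $\cE_c\simeq\Phi(K)-\re\mathcal Q(c,c)$, where the bilinear form
$$\mathcal Q(c_1,c_2)=\tr(ZV_1'\cR_0V_2')+\tfrac12\tr(ZV_1'ZV_2')$$
satisfies $\av{\mathcal Q(c_1,c_2)}\le C\|a_1\|_{L^2}\|a_2\|_{L^2}$.
\end{lem}

\begin{proof}
On the $j$th mode, $Z$ is convolution with $z_j=g_{\lambda_j-\mu}-g_{\lambda_j-\mu+\lambda_*}$. Here $g_\lambda$ is antiperiodic and equals $e^{-\lambda s}/(1+e^{-4S\lambda})$ on $(0,4S)$. Thus $z_j(0)=\mathsf n(\lambda_j-\mu+\lambda_*)-\mathsf n(\lambda_j-\mu)$, and
$$\tr(ZV)\simeq-2\int_{-S}^S\tr\big(\mathsf n(\cN-\mu)\Pi V\Pi\big)ds.$$
Next, $\tr K=\tr(ZV)-\tr(ZV\cR V)$. Compute the traces in the eigenbasis of $Z$, and use $\cR-\cR_0=-\cR_0V\cR$ together with \eqref{Vb} and \eqref{res}. This gives
\begin{align*}
|\tr(ZV\cR V)-\tr(ZV'\cR_0V')|&\le C\epsilon h\|b\cD|Z|^{1/2}\|_2^2,\\
|\tr(ZV_1'\cR_0V_2')|&\le Ch\|a_1\cD|Z|^{1/2}\|_2\|a_2\cD|Z|^{1/2}\|_2.
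\end{align*}
By \eqref{K2} we also have $\tr K^2\simeq\tr K'^2=\tr(ZV'ZV')$. With \eqref{S2} and Lemma \ref{detlem}, this proves everything except the bound for the second term of $\mathcal Q$.

For that term we use the identities
$$\int_0^{4S}|g_\lambda(s)g_{\lambda'}(-s)|\,ds=\frac{\mathsf n(\lambda')-\mathsf n(\lambda)}{\lambda-\lambda'},\qquad\int_\R\frac{\mathsf n(\lambda'-\mu)-\mathsf n(\lambda-\mu)}{\lambda-\lambda'}\,d\mu=1,$$
understood as limits when $\lambda=\lambda'$. They give
$$\int_0^{E_*}\int_0^{4S}|z_i(s)z_j(-s)|\,ds\,dE\le4h.$$
The matrices $\Pi V_k'\Pi$ do not depend on $E$. The Young and Cauchy--Schwarz inequalities therefore yield
$$\int_0^{E_*}|\tr(ZV_1'ZV_2')|\,dE\le4h\prod_{k=1,2}\Big(\int\|\Pi V_k'(s)\Pi\|_2^2\,ds\Big)^{1/2}.$$
Finally, $\|\Pi V_k'(s)\Pi\|_2^2\le C\sum_{\lambda_j\le\lambda_*}\|a_k(s)\cD e_j\|^2$, and \eqref{weyl} applies.
\end{proof}

\subsection{Carleman estimate}
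To control $\Phi$ we must count the small singular values of $1+K$. Let $N(\eta)$ be the number of those in $[0,\eta)$, and put $m=a+\epsilon|q|^{1/2}$.

\begin{lem}\label{carl}
There are $C_0\ge1$ and $\delta>0$, depending only on $n$ and $r$, such that
$$\av{N(e^{-C_0\kappa})}\le C\kappa^{-1/2}\int_{\{m>\delta\sqrt\kappa\}}m^3\,dxdt\qquad\text{for all }\kappa\ge1.$$
\end{lem}

\begin{proof}
\emph{Step 1: the reflection points.} For $f\in\mathbb H$ put
$$g=(1+K)f,\qquad v=Gf,\qquad u=v-\cR Vv.$$
Then $(D+W)u=(D_0+W)v$ and $Du=g$. Since $\|\cR\|\le Ch$, we have $\|u\|\le C\|f\|$. The symmetry $V(2S-s)=V(s)^*$ gives
$$\pd_s\langle u(s),u(2S-s)\rangle=\langle g(s),u(2S-s)\rangle-\langle u(s),g(2S-s)\rangle.$$
Integrate over $[-S,S]$ and use $u(3S)=-u(-S)$. This gives
\begin{equation}\label{pair}
\|u(S)\|^2+\|u(-S)\|^2\le\|g\|\,\|u\|.
\end{equation}
By \eqref{en} applied to $e^{-(\mu+1/h)s}u$, we have $\|u\|\le e^{C/h}(\|g\|+\|u(-S)\|)$. With \eqref{pair} this gives $\|u\|\le e^{C/h}\|g\|$. Since $f=D_0\cR_0(g+Wu)$, also $\|f\|\le e^{C/h}\|g\|$. So, if $C_0$ is large, $N(e^{-C_0\kappa})=0$ for $\kappa\ge1/(Sh)$.

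\emph{Step 2: the weighted estimate.} Let $1\le\kappa\le1/(Sh)$. Let $\psi$ be $2S$-periodic with $\psi=\kappa s^2/2$ on $[-S,S]$. Put $w=e^\psi v$ and
$$\mathfrak q(w)=\|\pd_sw\|^2+\|(\cN-\mu-\psi')w\|^2+\kappa\|w\|^2.$$
We have $e^\psi f=(\pd_s+\cN-\mu-\psi')w$. Expanding the square and integrating by parts gives
\begin{equation}\label{id}
\mathfrak q(w)=\|e^\psi f\|^2+2S\kappa\big(\|w(S)\|^2+\|w(-S)\|^2\big).
\end{equation}
By \eqref{res} and \eqref{Vb}, $\|e^\psi\cR Vv\|_+\le Ch^{1/2}\|m\cD w\|$. Since $f=g-W\cR Vv$ and $v=u+\cR Vv$, it follows that
$$\|e^\psi f\|\le\|e^\psi g\|+C\|m\cD w\|,\qquad\|w(\pm S)\|\le e^{\psi(S)}\|u(\pm S)\|+Ch^{1/2}\|m\cD w\|.$$
Insert these bounds in \eqref{id}, and use $\kappa h\le1$ and \eqref{pair}. We obtain
\begin{equation}\label{C}
\mathfrak q(w)\le C_1\|m\cD w\|^2+e^{C\kappa}\|g\|(\|g\|+\|f\|).
\end{equation}

\emph{Step 3: absorption on a subspace.} Let $m_\kappa=m1_{\{m>\delta\sqrt\kappa\}}$. Since $\|\cD w\|\le C\|w\|$, a small $\delta$ gives $C_1\|(m-m_\kappa)\cD w\|^2\le\frac14\mathfrak q(w)$.

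Cut $[-S,3S]$ into intervals $J$ of length $2S/\lceil\sqrt\kappa\rceil$. On $J$, the function $\psi'$ differs from its midpoint value $\psi'_J$ by at most $C\sqrt\kappa$. Take the normalized Neumann cosines of index $\nu\ge0$ on each $J$, and multiply them by the $e_j$. This gives an orthonormal basis of $\mathbb H$. Let $\cT$ be diagonal in this basis, with eigenvalues
$$\tau_{J,\nu,j}=\big(\kappa(1+\nu^2)+(\lambda_j-\mu-\psi_J')^2\big)^{-1/2}.$$
Then $\|\cT^{-1}w\|^2\le C\mathfrak q(w)$. Consequently $C_1\|m_\kappa\cD w\|^2\le\frac14\mathfrak q(w)$ as soon as $\cT^{-1}w$ is orthogonal to at most $C\|m_\kappa\cD\cT\|_3^3$ singular vectors of $m_\kappa\cD\cT$.

These are linear conditions on $f$. When they hold, \eqref{id} and \eqref{C} give
$$\|f\|^2\le\mathfrak q(w)\le2e^{C\kappa}\|g\|(\|g\|+\|f\|),$$
so $\|f\|\le e^{C_0\kappa}\|g\|$ for large $C_0$. By the min--max principle,
$$N(e^{-C_0\kappa})\le C\|m_\kappa\cD\cT\|_3^3.$$
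The squares of the normalized cosines are at most $C\sqrt\kappa$, and $\sum_\nu\int\tau_{J,\nu,j}^3\,dE\le Ch/\kappa$. Now \eqref{KSS} and \eqref{weyl} prove the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{key}}
Fix $\kappa_0\ge1$ and put $\eta=e^{-C_0\kappa_0}<\frac12$. Define
$$\log_\eta\tau=\begin{cases}\log\tau,&\tau\ge\eta,\\ \log\eta+\frac12(\tau^2\eta^{-2}-1),&0\le\tau\le\eta,\end{cases}$$
and
$$\Phi_\eta(K)=\tr\log_\eta|1+K|-\re\tr(K-\tfrac12K^2).$$
Since $0\le\log_\eta\tau-\log\tau\le\log_+(\eta/\tau)$, we have
$$|\Phi(K)-\Phi_\eta(K)|\le C_0\int_{\kappa_0}^\infty N(e^{-C_0\kappa})\,d\kappa.$$
Apply Lemma \ref{carl} and integrate in $\kappa$. As $m\le b$ and $m\to a$ pointwise, this gives
\begin{equation}\label{tail}
\limsup_{h\to0}\av{\Phi(K)-\Phi_\eta(K)}\le C\int_{\{a\ge\delta\sqrt{\kappa_0}\}}a^4\,dxdt.
\end{equation}

We claim that, for all trace class operators $K_1,K_2$,
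\begin{equation}\label{lip}
|\Phi_\eta(K_1)-\Phi_\eta(K_2)|\le(\eta^{-1}+6)(\|K_1\|_3+\|K_2\|_3)^2\|K_1-K_2\|_3.
\end{equation}
By approximation it suffices to consider matrices. The differential is
$$d\Phi_\eta=\re\tr\big((\mathcal Y-1+K)\,dK\big),\qquad\mathcal Y=\max(|1+K|,\eta)^{-2}(1+K)^*.$$
We have $\|\mathcal Y\|\le\eta^{-1}$ and $\mathcal Y(1+K)=1-\mathcal P$, where $\mathcal P=(1-\eta^{-2}|1+K|^2)_+$. On the range of $\mathcal P$ we have $\|Kf\|\ge\frac12\|f\|$, so the rank of $\mathcal P$ is at most $8\|K\|_3^3$. Hence
$$\|\mathcal Y-1+K\|_{3/2}=\|\mathcal YK^2-\mathcal P(1-K)\|_{3/2}\le(\eta^{-1}+6)\|K\|_3^2.$$
Integration along the segment from $K_1$ to $K_2$ proves \eqref{lip}.

Let $\tilde c$ be a second triple, and put $d=|A-\tilde A|+|B-\tilde B|$. Combine Lemma \ref{quad}, \eqref{tail}, \eqref{lip} and \eqref{K3}, using H\"older's inequality and the linearity of $K'$. We get
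\begin{align*}
\limsup_{h\to0}\av{\cE_c-\cE_{\tilde c}}\le{}&C\|a+\tilde a\|_{L^2}\|d\|_{L^2}+C\eta^{-1}\|a+\tilde a\|_{L^3}^2\|d\|_{L^3}\\
&+C\int_{\{a\ge\delta\sqrt{\kappa_0}\}}a^4+C\int_{\{\tilde a\ge\delta\sqrt{\kappa_0}\}}\tilde a^4.
\end{align*}
Every bound used, including the rate of each term that tends to zero with $h$, is uniform in the truncation $\lambda$. The choice $\tilde c=0$ proves the first assertion. For the second, take $\tilde c=c^k$, let $k\to\infty$, and then let $\kappa_0\to\infty$. The last integral tends to zero because the functions $(a^k)^4$ are uniformly integrable.\qed

\section{Recovery from the DN map}

We first prove a local statement. Put $r_1=R(4)+2$ and $R_0=R(r_1)$.

\begin{prop}\label{local}
Let $\overline{\BB_{R_0}}\subset\cO$. Suppose that $c_1,c_2\in\mathcal C(\cO)$ are matched on $\BB_1$ and that $L_{c_1}=L_{c_2}$ in $\BB_1\times(0,T)$. Then \eqref{gauge} holds in $\BB_4\times(0,T)$ for some $\phi\in L^p(0,T;W^{1,p}(\BB_4))$ that vanishes on $\BB_1\times(0,T)$.
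\end{prop}

\subsection{The integral identity}
Let $\chi\in C_c^\infty(0,T)$ and $\theta\in C_c^\infty(0,E_*)$, and put $f(\lambda)=\int_\lambda^\infty\theta$. The function $\mathsf n-1_{(-\infty,0)}$ is odd and decays exponentially. Hence, uniformly in $\lambda$,
$$\int\theta(E)\,\mathsf n\big((\lambda-E)/h\big)dE=f(\lambda)+O(h^2).$$
By the semiclassical functional calculus \cite[Chapter 8]{DS}, the Weyl symbol of $f(h\cN)$ is $f(|\eta|^2+|y|^2/4)+O(h^2)$ in the Schwartz class. Therefore, in $C^1$,
$$(2\pi h)^n\sum_jf(h\lambda_j)e_j(y)^2=\varrho(y)+O(h^2),\qquad\varrho(y)=|\BB_1|\int\theta(E)\big(E-\tfrac14|y|^2\big)_+^{n/2}dE.$$
The function $\varrho$ is smooth and supported in $\BB_r$. Using \eqref{coord}, define
$$\mathsf P(x,s)=(\cosh s)^n\varrho(y),\qquad\mathsf J(x,s)=\sech^2s\,(\xi-y\sinh s)\,\mathsf P.$$
These are the density and the current of $\varrho$ transported along the curves \eqref{coord}. So $\pd_s\mathsf P+\nabla\cdot\mathsf J=0$. Moreover, $\mathsf P(\cdot,\pm S)$ is supported in $\BB_1$.

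Since the $e_j$ are real, \eqref{V} and \eqref{weyl} give
$$(2\pi h)^n\iint\chi(t_0)\theta(E)\int_{-S}^S\tr\big(\mathsf n(\cN-\mu)\Pi V\Pi\big)ds\,dE\,dt_0=\mathcal L_h(c)+O_c(h^2),$$
where
$$\mathcal L_h(c)=\int_{-S}^S\!\iint\chi(t-h\tanh s)\Big[-\tfrac12A\cdot\mathsf J+h\sech^2s\,\big((\tfrac12A-B)\cdot\nabla\mathsf P+q\mathsf P\big)\Big]dxdt\,ds.$$
For triples $c,\tilde c$ matched on $\BB_1$, Proposition \ref{data} now yields
\begin{equation}\label{ident}
\limsup_{h\to0}h^{-1}|\mathcal L_h(c-\tilde c)|\le C_{\chi,\theta}\limsup_{h\to0}\av{\cE_c-\cE_{\tilde c}}.
\end{equation}

To invert this relation we use two classical facts; for the second see \cite[Chapter VI]{CH}.

\begin{lem}\label{radon}
\emph{(a)} Let $M$ be continuous on $[0,r)$ and zero near $0$. Let $k_1,k_2\in L^1(0,1)$ be positive near $1$. If
$$\int_0^1\!\!\int_0^1k_1(\tau)k_2(\tau')M(\rho\tau\tau')\,d\tau d\tau'=0\quad\text{for }0<\rho<r,$$
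then $M=0$.

\emph{(b)} If a smooth function $g$ has integral zero over every sphere with centre in $\BB_{1/8}$ and radius less than $r$, then $g=0$ in $\BB_r$.
\end{lem}

\begin{proof}
Part (a) is Titchmarsh's convolution theorem in the variable $\log\rho$. In (b), the integrals of $g$ over the corresponding balls vanish. Differentiating them with respect to the centre shows that $x_ig$ satisfies the same hypothesis. By induction, $g$ is orthogonal to all polynomials on each sphere.
\end{proof}

\subsection{Recovery of the first order coefficient}
Assume the hypotheses of Proposition \ref{local}, and take $r=r_1$. By \eqref{ident} and Proposition \ref{key}, $\mathcal L_h(c_1-c_2)\to0$. Put $\mathcal A=\int\chi(t)(A_1-A_2)\,dt$. The limit says that
$$\int\varrho(y)\int_{\gamma_y}\mathcal A\cdot dx\;dy=0,\qquad\gamma_y(s)=x_0+y\sech s+\xi\tanh s,\quad|s|\le S.$$
By averaging in $x_0$, we may replace $\mathcal A$ by a mollification at any scale below $1/8$, provided $x_0\in\BB_{1/8}$. Then $\mathcal A=0$ on $\BB_{1/2}$. We may therefore extend $\gamma_y$ to $s\in\R$ and close it by the segment between $x_0\pm\xi$.

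The closed curve bounds the half ellipse $\{x_0+\tau y+\tau'\xi:\tau>0,\ \tau^2+\tau'^2<1\}$. Apply Stokes' formula with $\beta=d\mathcal A$, and differentiate at $\xi=0$. For every $\xi\in\R^n$ we get
$$\int\varrho(y)\int_0^1\sqrt{1-\tau^2}\;\beta(x_0+\tau y)(y,\xi)\,d\tau\,dy=0.$$
Let $\theta$ tend to the Dirac mass at $\rho^2/4$. We obtain the hypothesis of Lemma \ref{radon}(a) with $k_1=(1-\tau^2)^{1/2}$, $k_2=\tau^n(1-\tau^2)^{n/2}$ and
$$M(\rho)=\int_{|z|=1}\beta(x_0+\rho z)(z,\xi)\,dz=\rho^{1-n}\int_{|x-x_0|<\rho}\sum_{i,j}\xi_j\,\pd_i\beta_{ij}\,dx.$$
So $M=0$, and Lemma \ref{radon}(b) gives $\sum_i\pd_i\beta_{ij}=0$ in $\BB_{r_1}$. As $d\beta=0$, the components of $\beta$ are harmonic there. They vanish near the origin, so $\beta=0$ in $\BB_{r_1}$.

Removing the mollification and varying $\chi$, we conclude that $dA_1=dA_2$ in $\BB_{r_1}\times(0,T)$. By Poincar\'e's lemma and a cutoff, there is $\phi\in L^p(0,T;W^{1,p}(\cO))$, compactly supported in $x$, such that
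$$A_2=A_1+2\nabla\phi\quad\text{on }\BB_{R(4)}\times(0,T),\qquad\phi=0\quad\text{on }\BB_1\times(0,T).$$

\subsection{Recovery of the zero order coefficients}
Now take $r=4$. Define $F$ and $F_0$ as after \eqref{gauge}. We must show that the distribution
$$\Xi=\pd_t\phi-\nabla\cdot F-F_0$$
vanishes in $\BB_4\times(0,T)$. It vanishes in $\BB_1\times(0,T)$ by hypothesis.

Let $\phi_k\to\phi$ be time mollifications, and let $F^k\to F$ in $L^p$ be smooth with compact support. Put $F_0^k=\pd_t\phi_k-\nabla\cdot F^k$, and form $c^k=c_1^{\phi_k}$ with this decomposition of $\pd_t\phi_k$. By Lemma \ref{gaugelem}, $c^k$ and $c_2$ are matched on $\BB_1$. Also $(A^k,B^k)\to(A_2,B_2)$ in $L^p(\BB_{R(4)}\times(0,T))$. The potentials $q^k$ need not stay bounded, but Proposition \ref{key} allows this. With \eqref{ident} we get
\begin{equation}\label{lim}
\lim_{k\to\infty}\limsup_{h\to0}h^{-1}|\mathcal L_h(c_2-c^k)|=0.
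\end{equation}

Put $\vartheta=\phi-\phi_k$, so that $A_2-A^k=2\nabla\vartheta$ on the support of $\mathsf P$. We integrate by parts using $\pd_s\mathsf P+\nabla\cdot\mathsf J=0$. There are no terms at $s=\pm S$, because $\vartheta=0$ on $\BB_1$. This gives
$$-\iiint\chi(t-h\tanh s)\,\nabla\vartheta\cdot\mathsf J=-h\iiint\sech^2s\;\chi'(t-h\tanh s)\,\vartheta\,\mathsf P.$$
Let $\overline{\mathsf P}=\int_{-S}^S\mathsf P\sech^2s\,ds$. It follows that
$$\lim_{h\to0}h^{-1}\mathcal L_h(c_2-c^k)=\big\langle\pd_t\phi-\nabla\cdot F+q_2-q_1+|\nabla\phi_k|^2+A_1\cdot\nabla\phi_k,\ \chi\otimes\overline{\mathsf P}\big\rangle.$$
Letting $k\to\infty$ and using \eqref{lim}, we find $\langle\Xi,\chi\otimes\overline{\mathsf P}\rangle=0$.

Take $\xi=0$, and let $g$ be a mollification of $\int\chi\,\Xi\,dt$ as before. Then
$$\int\varrho(y)\int_{-S}^Sg(x_0+y\sech s)\sech^2s\,ds\,dy=0,\qquad x_0\in\BB_{1/8}.$$
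Lemma \ref{radon}(a) applies to the spherical means of $g$ about $x_0$, with the same $k_2$ and with $k_1=\tau(1-\tau^2)^{-1/2}1_{\{\tau>\sech S\}}$. By Lemma \ref{radon}(b), $g=0$ in $\BB_4$. Hence $\Xi=0$ in $\BB_4\times(0,T)$, which proves Proposition \ref{local}.\qed

\subsection{Proof of Theorem \ref{main}}
Gauge equivalence implies equality of the DN maps by Lemma \ref{gaugelem}. Conversely, assume $\Lambda^\Gamma_{c_1}=\Lambda^\Gamma_{c_2}$.

For $t'\in(0,T)$ and $f\in L^2(\omega)$ write $u_j=\cU_{c_j}(\cdot,t')f$. Call an open set $\cV\subset\cO$ \emph{good} if there is $\phi\in L^p(0,T;W^{1,p}_{loc}(\cV))$ with two properties:
\begin{itemize}
\item \eqref{gauge} holds in $\cV\times(0,T)$;
\item for almost every $t'$ and every $f\in L^2(\omega)$, $u_2=e^\phi u_1$ in $\cV\times(t',T)$.
\end{itemize}
By Lemma \ref{match}, $\omega$ is good with $\phi=0$.

The function $\phi$ is unique. Indeed, \eqref{gauge} determines $\nabla\phi$ and $\pd_t\phi$, so on a ball two choices differ by a constant. If the constant were nonzero, $u_1$ would vanish on that ball for $t>t'$. Lemma \ref{ucp} would then give $f=0$ for every $f\in L^2(\omega)$, which is absurd. So the union of all good sets is good. Let $\cV_0$ be a component of this union that meets $\omega$.

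Suppose that $\cV_0\ne\cO$. Since $\cO$ is connected, we can choose $x_*\in\cV_0$ very close to a point of $\pd\cV_0\cap\cO$. After a translation and a parabolic dilation we may assume that
$$x_*=0,\qquad\operatorname{dist}(0,\pd\cV_0)=2,\qquad\overline{\BB_{R_0}}\subset\cO.$$
Choose a connected open set $\cV_1\Subset\cV_0$ that contains $\BB_1$ and meets $\omega$. Choose $\zeta\in C_c^\infty(\cV_0)$ equal to $1$ on $\cV_1$, and put $c_3=c_1^{\zeta\phi}$.

Then $L_{c_3}=L_{c_2}$ on $\cV_1$. By Lemma \ref{gaugelem} and strong continuity, $1_{\cV_1}(\cU_{c_3}-\cU_{c_2})1_\omega=0$. So for $g\in L^2(\cV_1)$ the function $(\cU_{c_3}(t,\cdot)-\cU_{c_2}(t,\cdot))^*g$ vanishes on $\omega$. It solves the adjoint equation in $\cV_1\times(0,t)$, so it vanishes there by Lemma \ref{ucp}. Thus $c_3$ and $c_2$ are matched on $\cV_1$.

Proposition \ref{local} gives a gauge $\phi'$ from $c_3$ to $c_2$ on $\BB_4$, equal to zero on $\BB_1$. Take $\zeta'\in C_c^\infty(\BB_4)$ equal to $1$ on $\BB_3$. By Lemma \ref{gaugelem}, for almost every $t'$ the function $e^{\zeta\phi+\zeta'\phi'}u_1$ belongs to $X_0$ and is annihilated by $L_{c_2}$ in $\BB_3\times(t',T)$. It equals $u_2$ on $\BB_1$, hence on $\BB_3$ by Lemma \ref{ucp}. So $\BB_3$ is good, with gauge $\zeta\phi+\phi'$. This contradicts $\operatorname{dist}(0,\pd\cV_0)=2$.

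Therefore $\cO$ is good, and $\phi=0$ on $\omega$. Since $2\nabla\phi=A_2-A_1\in L^p$, Poincar\'e's inequality gives $\phi\in L^p(0,T;W^{1,p}(\Omega))$. For almost every $t$ the function $\phi(t)$ is continuous in $\cO$, so it vanishes on $\Gamma$. Finally, \eqref{gauge} in $\cO\times(0,T)$ is exactly \eqref{gaugew}.\qed

\subsection{Proof of Corollary \ref{cor}}
Let $\phi$ be the gauge just constructed on $\cO$. In cases (1) and (2), \eqref{gauge} reads
$$\pd_t\phi\mp\Delta\phi+(A_1+\nabla\phi)\cdot\nabla\phi=0\quad\text{in }\cO\times(0,T),$$
with the upper sign in case (1). Here $A_1+\nabla\phi\in L^p$. The function $\phi$ is locally in $X$, because $\phi\in L^2H^1$ and $\pd_t\phi\in L^2H^{-1}$. Since $\phi=0$ on $\omega$, Lemma \ref{ucp} gives $\phi=0$; in case (2) we first reverse time. In case (3), $\nabla\phi=0$ and $\phi=0$ on $\omega$, so again $\phi=0$.\qed

\end{document}
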